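\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\CT}{\mathcal{C}}
\newcommand{\CTb}{\overline{\mathcal{C}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\title{Singular potentials cannot hide in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}
We prove uniqueness for planar inverse boundary value problems with
rough coefficients. The Cauchy data of a Schr\"odinger operator
determine every complex potential in $L^p$, $p>1$, and in fact every
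complex measure of Kato class. Boundary measurements also determine a
bounded complex conductivity with one derivative in $L^2$ and, at a
single nonzero frequency, a bounded measurable Riemannian metric up to
isometry. The proofs use exponential solutions that concentrate at the
edge of the convex hull of the set where two media differ.

\section{Introduction}
A body probed with alternating current responds through a complex
conductivity, and a membrane probed at a fixed frequency responds
through a potential. Neither coefficient need be smooth. A wire attached
to the membrane, for example, contributes a potential that is a measure
on a curve. Calder\'on's problem \cite{Calderon} asks whether
measurements at the boundary determine such coefficients.

In three or more dimensions, the solutions of Sylvester and Uhlmann
\cite{SU} recover each Fourier coefficient of a potential as a limit. In
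the plane no parameter is left over for that limit, and the same
solutions give only asymptotic information at high frequencies. Sun and
Uhlmann \cite{SunUhlmann} obtained generic uniqueness. Global uniqueness
was first proved for \emph{positive} conductivities, by Nachman
\cite{Nachman}, whose result covers the potentials in $L^p$, $p>1$, that
arise from them. It was extended to conductivities in $W^{1,p}$, $p>2$,
in \cite{BrownUhlmann}, to $L^\infty$ in \cite{AP}, and to those with
logarithm in $H^1$ in \cite{NRT}. These proofs rely on the absence of
exceptional complex frequencies, which fails for general potentials.

Bukhgeim \cite{Bukhgeim} reached general potentials by introducing
quadratic phases. His method was carried to $L^p$ with $p>2$ in
\cite{BIY}, and to $p>4/3$ by Bl{\aa}sten, Tzou and Wang \cite{BTW}. The
direct problem makes sense for every $p>1$, so this left the range
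$1<p\le 4/3$ open. Complex conductivities with two derivatives and a
small imaginary part were treated in \cite{Francini}, and complex
Lipschitz conductivities in \cite{LTV}. Smooth metrics with lower order
terms were treated in \cite{IUY}. These are the closest results known to
us.

In this paper we prove uniqueness for all $p>1$, and beyond the $L^p$
scale for the whole Kato class. We allow an unknown measurable conformal
structure at the same time. We also prove uniqueness for complex
conductivities in the scale invariant space $H^1\cap L^\infty$. We do not
treat complex conductivities that are merely bounded, or potentials that
are merely integrable.

The idea comes from the proof by Bl{\aa}sten, P\"aiv\"arinta and
Sylvester that corners always scatter \cite{BPS}. They insert in an
orthogonality relation a solution that decays exponentially away from an
extreme point of the convex hull of a scatterer. The relation then says
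that a Laplace transform is small, and a lower bound for that transform
gives a contradiction. Exponentials are also used to locate convex hulls
in Ikehata's enclosure method \cite{Ikehata}, and recently in
\cite{HZZZ}. These works get their lower bounds from a jump or a sign
condition at the edge of the support.

We apply the argument to the \emph{difference} of two media. Nothing is
known about that difference at the edge of its support, where it may
oscillate and vanish to infinite order. In exchange, we may choose both
solutions in the orthogonality relation. In the plane the complex
characteristic variety of the Laplacian is a pair of lines, whose sum is
all of $\C^2$. We therefore see the Laplace transform at every complex
frequency, and Plancherel's theorem supplies the lower bound. The
frequencies at which we lose control fill two discs of fixed size, and
these become negligible when the weight concentrates at the edge of the
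support.

Three further tools are borrowed. They are the first order system of
Brown and Uhlmann \cite{BrownUhlmann}, a maximal inequality of Nachman,
Regev and Tataru \cite{NRT}, and the recovery of isothermal coordinates
from exponential solutions \cite{Sylvester,ALP}.

\medskip
We identify $\R^2$ with $\C$ and write $z=x+iy$. Functions are complex
valued and the dot product is bilinear, so that
\begin{equation}\label{dot}
\nabla u\cdot\nabla v=2\big(\partial u\,\db v+\db u\,\partial v\big).
\end{equation}
Throughout, $\Omega$ is a bounded Lipschitz domain. Our model is
\begin{equation}\label{model}
-\nabla\cdot A\nabla u+Vu=0\quad\text{in }\Omega .
\end{equation}
The \emph{conformal structure} $A$ is a bounded measurable field of real
symmetric positive definite matrices with $\det A=1$. The Schr\"odinger
equation is the case $A=I$. The \emph{potential} $V$ is a \emph{Kato
measure} carried by $\Omega$. By a Kato measure we mean a finite,
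compactly supported, complex Borel measure with
\begin{equation}\label{kato}
\lim_{\delta\to0}\ \sup_{z\in\C}\int_{|z-w|<\delta}
\log\Big(1+\frac1{|z-w|}\Big)\,d|V|(w)=0 .
\end{equation}
H\"older's inequality shows that functions in $L^p(\Omega)$, $p>1$,
satisfy \eqref{kato}. So do functions in $L\log L$, and bounded densities
on Lipschitz graphs.

A \emph{solution} of \eqref{model} is a distributional solution in
$H^1(\Omega)\cap C(\overline\Omega)$. Its \emph{Cauchy data} consist of
$u|_{\partial\Omega}$ and the weak conormal derivative
\[
C_c^\infty(\C)\ni\eta\longmapsto
\int_\Omega A\nabla u\cdot\nabla\eta+\int_\Omega u\eta\,dV .
\]
The Cauchy data of $(A,V)$ are the set of Cauchy data of all solutions.
When $V\in L^p$ with $p>1$, it is customary to admit all solutions in
$H^1(\Omega)$. That set is the graph of the Dirichlet-to-Neumann map
whenever the map exists. Our results hold with either convention.

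A quasiconformal map $\Psi$ sends $V$ to the image measure $\Psi_*V$, and
sends $A$ to
\[
\Psi_*A=\frac{D\Psi\,A\,D\Psi^T}{\det D\Psi}\circ\Psi^{-1}.
\]
If $\Psi$ is the identity outside $\Omega$, this change of variables
leaves the Cauchy data unchanged. We will show that it is the only
ambiguity.

\section{Every Difference Is Visible}

\begin{theorem}\label{main}
Suppose that
\begin{enumerate}[i)]
\item $A_1,A_2$ are conformal structures on $\Omega$, and $V_1,V_2$ are
Kato measures carried by $\Omega$;
\item $(A_1,V_1)$ and $(A_2,V_2)$ have the same Cauchy data.
\end{enumerate}
Then there is a quasiconformal map $\Psi$ of the plane, equal to the
identity outside $\Omega$, with $\Psi_*A_1=A_2$ and $\Psi_*V_1=V_2$. If
$A_1=A_2$, then $V_1=V_2$.

In particular, the Cauchy data of $-\Delta+V$ determine every complex
potential $V\in L^p(\Omega)$, $p>1$.
\end{theorem}

\begin{corollary}
Let $g_1,g_2$ be bounded, measurable, uniformly positive metrics on
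$\Omega$. If the equations $(\Delta_{g_j}+k^2)u=0$ have the same Cauchy
data for one $k\neq0$, then $g_1=\Psi^*g_2$ almost everywhere, for a
quasiconformal $\Psi$ which is the identity outside $\Omega$.
\end{corollary}
\begin{proof}
The equations have the form \eqref{model} with
$A_j=\sqrt{\det g_j}\,g_j^{-1}$ and $V_j=-k^2\sqrt{\det g_j}$. The
identity $\Psi_*V_1=V_2$ says that
$\sqrt{\det g_1}=(\sqrt{\det g_2}\circ\Psi)\det D\Psi$. With this,
$\Psi_*A_1=A_2$ becomes $D\Psi\,g_1^{-1}D\Psi^T=g_2^{-1}\circ\Psi$.
\end{proof}

Our second result concerns the equation $\nabla\cdot\gamma\nabla v=0$ and
its Dirichlet-to-Neumann map
$\Lambda_\gamma:v|_{\partial\Omega}\mapsto\gamma\partial_\nu v|_{\partial\Omega}$.

\begin{theorem}\label{admittivity}
Suppose that $\gamma_1,\gamma_2\in H^1(\Omega)\cap L^\infty(\Omega)$ are
complex valued, with real parts bounded below by a positive constant. If
$\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
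\end{theorem}

Both theorems follow from a statement about products of gradients. Recall
that, by Trudinger's inequality \cite[Theorem 7.15]{GT}, a compactly
supported $\ell\in H^1(\C)$ has $e^{\pm\ell}\in L^s_\loc$ for all
$s<\infty$.

\begin{theorem}\label{density}
Let $D$ be a disc, and let $\ell_1,\ell_2\in H^1(\C)$ be complex valued
with compact support. Suppose that $W\in L^3(D)$ satisfies
\begin{equation}\label{ortho}
\int_D W\,\nabla v_1\cdot\nabla v_2=0
\end{equation}
whenever $v_j\in W^{1,3}(D)$ and $\nabla\cdot e^{2\ell_j}\nabla v_j=0$ in
$D$. Then $W=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{admittivity}]
With the principal branch of the logarithm,
$\ell_j=\frac12\log\gamma_j$ belongs to $H^1(\Omega)$. We extend it to a
compactly supported function in $H^1(\C)$, and choose a disc
$D\supset\overline\Omega$. The functions $v_j$ of Theorem \ref{density}
restrict to $H^1$ solutions in $\Omega$. Each $\Lambda_{\gamma_j}$ is
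symmetric for the bilinear pairing, so
\[
\int_\Omega(\gamma_1-\gamma_2)\nabla v_1\cdot\nabla v_2
=\langle\Lambda_{\gamma_1}v_1,v_2\rangle
-\langle\Lambda_{\gamma_2}v_2,v_1\rangle=0 .
\]
This is \eqref{ortho}, with $W=\gamma_1-\gamma_2$ in $\Omega$ and $W=0$
elsewhere.
\end{proof}

Here is the plan of the proof of Theorem \ref{density}. We take $v_1$ to
grow like $e^{az}$ and $v_2$ to grow like $e^{\bar b\bar z}$. The classical
choice $b=-a$ makes the product of the exponentials unimodular. We choose
instead
\begin{equation}\label{ab}
a=\tau+k,\qquad b=\tau-k,\qquad \tau>0,\quad k\in\C .
\end{equation}
The product then has modulus $e^{2\tau x}$ for every $k$, and the leading
term of \eqref{ortho} is the Fourier transform of a function weighted by
$e^{2\tau x}$. The other terms are small in $L^2(dk)$, uniformly in
$\tau$, outside two discs of fixed radius. Plancherel's theorem will then
bound the $L^2$ norm of the weighted function by its $L^1$ norm. This
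cannot persist as $\tau\to\infty$.

We use the Fourier transform
\[
\widehat f(k)=\int_\C e_k f,\qquad e_k(z)=e^{kz-\bar k\bar z},
\]
for which $|e_k|=1$ and $\norm{\widehat f}_2=\pi\norm f_2$. Integrals over
$\C$ are taken with respect to area unless a measure is indicated. The
Cauchy transforms $\CT$ and $\CTb$ are the convolutions with $1/(\pi z)$
and $1/(\pi\bar z)$. They are right inverses of $\db$ and $\partial$, and
they map $L^{4/3}(\C)$ boundedly to $L^4(\C)$ by the
Hardy--Littlewood--Sobolev inequality.

The first ingredient is a family of solutions, which we construct in
Section~\ref{sectionCGO}.

\begin{theorem}\label{cgo}
Let $\ell\in H^1(\C)$ have compact support. There exist $R_0$ and a
nonnegative function $\omega\in L^4(\C)$ with the following property. For
each $a\in\C$ with $|a|>R_0$, the equation
$\nabla\cdot e^{2\ell}\nabla v=0$ has a solution $v\in W^{1,3}_\loc(\C)$
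such that
\begin{equation}\label{cgoform}
e^{\ell}\partial v=e^{az}(1+h),\qquad
e^{\ell}\,\db v=e^{\bar a\bar z}\,n,\qquad h=\CT\rho,
\end{equation}
where
\begin{equation}\label{cgoest}
\norm h_4+\norm n_4+\norm\rho_{4/3}\le\omega(a).
\end{equation}
\end{theorem}

No pointwise rate of decay is claimed in \eqref{cgoest}. What we need is
integrability in $a$. The second ingredient is an estimate of the same
kind. It is due to Nachman, Regev and Tataru \cite{NRT}, and we include a
proof in Section \ref{sectionEstimates}.

\begin{proposition}\label{L4}
There is an absolute constant $c_0$ such that, for all compactly
supported $f\in L^2(\C)$,
\[
\Big(\int_\C\norm{\CT(e_kf)}_4^4\,dk\Big)^{1/4}\le c_0\norm f_2 .
\]
The same estimate holds for $\CTb$.
\end{proposition}

The last ingredient is elementary. It takes the place of the corner in
\cite{BPS}.

\begin{lemma}\label{edge}
If $F\in L^2(\C)$ has compact support and is not zero, then
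\[
\lim_{\tau\to+\infty}
\frac{\norm{e^{2\tau x}F}_1}{\norm{e^{2\tau x}F}_2}=0 .
\]
\end{lemma}
\begin{proof}
The quotient is unchanged by translations, so we may assume that the
maximum of $x$ on the essential support of $F$ is zero. Let $d$ be the
diameter of that support, and let $\delta>0$. The part of the support in
$\{x>-\delta\}$ has area at most $d\delta$. Hence
\[
\norm{e^{2\tau x}F}_1\le(d\delta)^{1/2}\norm{e^{2\tau x}F}_2
+e^{-2\tau\delta}\norm F_1 .
\]
We also have
$\norm{e^{2\tau x}F}_2\ge e^{-\tau\delta}\norm F_{L^2(\{x>-\delta/2\})}$,
and the last norm is positive. The upper limit of the quotient is
therefore at most $(d\delta)^{1/2}$, for every $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $F=We^{-\ell_1-\ell_2}$, extended by zero outside $D$. It belongs to
$L^2(\C)$. Fix $\tau>0$ and put $f=e^{2\tau x}F$.

We apply Theorem \ref{cgo} to $\ell_1$ and to $\bar\ell_2$, and call the
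resulting bounds $\omega_1$ and $\omega_2$. Choose $\varepsilon>0$ with
$2c_0\varepsilon+2\varepsilon^2\le1$. Then choose $R$, larger than both
values of $R_0$, so that
\begin{equation}\label{tail}
\norm{\omega_j}_{L^4(\{|a|>R\})}\le\varepsilon,\qquad j=1,2 .
\end{equation}
This $R$ does not depend on $\tau$. Let
\[
E_\tau=\{k\in\C:\ |\tau+k|>R\ \text{ and }\ |\tau-k|>R\}.
\]

For $k\in E_\tau$, define $a$ and $b$ by \eqref{ab}. Let $v_1$ be the
solution for $\ell_1$ with parameter $a$. Let $v_2$ be the complex
conjugate of the solution for $\bar\ell_2$ with parameter $b$. Then $v_2$
solves the equation for $\ell_2$, and
\[
e^{\ell_2}\db v_2=e^{\bar b\bar z}(1+\bar h_2),\qquad
e^{\ell_2}\partial v_2=e^{bz}\,\bar n_2,\qquad
\bar h_2=\CTb\bar\rho_2 .
\]
Because $e^{az+\bar b\bar z}=e^{2\tau x}e_k$ and
$e^{\bar a\bar z+bz}=e^{2\tau x}e_{-k}$, formula \eqref{dot} gives
\[
e^{\ell_1+\ell_2}\nabla v_1\cdot\nabla v_2
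=2e^{2\tau x}\Big(e_k(1+h_1)(1+\bar h_2)+e_{-k}\,n_1\bar n_2\Big).
\]
Thus \eqref{ortho} becomes
\begin{equation}\label{expanded}
-\widehat f(k)=\int e_kfh_1+\int e_kf\bar h_2
+\int f\big(e_kh_1\bar h_2+e_{-k}n_1\bar n_2\big).
\end{equation}

In the first two integrals we move the Cauchy transform to the other
factor:
\[
\int e_kfh_1=-\int\rho_1\,\CT(e_kf),\qquad
\int e_kf\bar h_2=-\int\bar\rho_2\,\CTb(e_kf).
\]
The double integrals converge absolutely, since $f$ and $\rho_j$ belong
to $L^{4/3}$. H\"older's inequality and \eqref{cgoest} now turn
\eqref{expanded} into
\begin{multline*}
|\widehat f(k)|\le
\norm{\CT(e_kf)}_4\,\omega_1(\tau+k)
+\norm{\CTb(e_kf)}_4\,\omega_2(\tau-k)\\
+2\norm f_2\,\omega_1(\tau+k)\,\omega_2(\tau-k).
\end{multline*}
Each term on the right is a product of two functions of $k$ in
$L^4(E_\tau)$. By Proposition \ref{L4} and \eqref{tail},
\begin{equation}\label{good}
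\norm{\widehat f}_{L^2(E_\tau)}
\le(2c_0\varepsilon+2\varepsilon^2)\norm f_2\le\norm f_2 .
\end{equation}

The complement of $E_\tau$ has area at most $2\pi R^2$, and there we use
only $|\widehat f|\le\norm f_1$. Together with \eqref{good}, this gives
\[
\pi^2\norm f_2^2=\norm{\widehat f}_2^2
\le\norm f_2^2+2\pi R^2\norm f_1^2 .
\]
Since $2\pi<\pi^2-1$, we conclude that
\[
\norm{e^{2\tau x}F}_2\le R\,\norm{e^{2\tau x}F}_1
\qquad\text{for every }\tau>0 .
\]
Lemma \ref{edge} forces $F=0$, and hence $W=0$.
\end{proof}

Proposition \ref{L4} is proved in Section \ref{sectionEstimates} and
Theorem \ref{cgo} in Section \ref{sectionCGO}. In Section
\ref{sectionMain} we deduce Theorem \ref{main} from Theorem
\ref{density}.

\section{Estimates for the Cauchy and Faddeev Kernels}
\label{sectionEstimates}

Let $M$ be the centered Hardy--Littlewood maximal operator, which is
bounded on $L^2(\C)$. We will use the standard fact that
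$|K*f|\le\norm K_1\,Mf$ whenever $|K|$ is integrable, radial and
decreasing.

\begin{proof}[Proof of Proposition \ref{L4}]
We may assume that $f\ne0$. For $t>0$ we split the Cauchy kernel as
\[
\frac1{\pi z}=K_t+L_t,\qquad
K_t=\frac{e^{-|z|^2/t^2}}{\pi z},\qquad
L_t=\frac{1-e^{-|z|^2/t^2}}{\pi z}.
\]
Since $\norm{K_t}_1=\sqrt\pi\,t$,
\begin{equation}\label{near}
|K_t*(e_kf)(z)|\le\sqrt\pi\,t\,Mf(z).
\end{equation}
The second piece has the representation
\[
L_t(z)=\frac1{\pi^2}\int_\C
\frac{e^{-t^2|\kappa|^2}}{\bar\kappa}\,e_{-\kappa}(z)\,d\kappa .
\]
Indeed, both sides tend to zero at infinity, and applying $\db$ to either
gives $e^{-|z|^2/t^2}/(\pi t^2)$. It follows that
\begin{equation}\label{far}
|L_t*(e_kf)(z)|\le\frac1{\pi^2}\int_\C
\frac{e^{-t^2|\kappa|^2}}{|\kappa|}\,|\widehat f(k+\kappa)|\,d\kappa
\le\frac{M\widehat f(k)}{\sqrt\pi\,t}.
\end{equation}
We add \eqref{near} and \eqref{far} and minimize over $t$. Wherever
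$Mf(z)$ is finite, this yields
\[
|\CT(e_kf)(z)|^4\le16\,\big(Mf(z)\big)^2\big(M\widehat f(k)\big)^2 .
\]
Integration in $z$ and $k$, the maximal theorem and Plancherel's theorem
give the estimate for $\CT$. The estimate for $\CTb$ follows by complex
conjugation.
\end{proof}

To pass from potentials to conductivities we need one solution without
zeros. We obtain it from Faddeev's Green function \cite{Faddeev}. For
potentials in $L^p$ this construction is classical; see \cite{Nachman}.

\begin{proposition}\label{faddeev}
Let $V$ be a Kato measure. For each sufficiently large real $a$ there is
exactly one $\sigma\in H^1_\loc(\C)\cap C(\C)$ with
\[
\Delta\sigma=\sigma V,\qquad \lim_{|z|\to\infty}e^{-az}\sigma(z)=1 .
\]
Moreover, $\norm{e^{-az}\sigma-1}_\infty\to0$ as $a\to+\infty$.
\end{proposition}
\begin{proof}
Let $E_1$ be the exponential integral. The function
$E_1(\zeta)+\log\zeta$ is entire, and
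$|E_1(\zeta)|\le c\,|e^{-\zeta}|/|\zeta|$ when $|\zeta|\ge1$ and
$|\arg\zeta|\le\pi$; see \cite[\S6.2 and \S6.12]{NIST}. Hence
\[
G(z)=-\frac1{2\pi}\operatorname{Re}E_1(-z)
\]
is the sum of $\frac1{2\pi}\log|z|$ and a function harmonic in the whole
plane. The kernel $\Gamma_a(z)=e^{-az}G(az)$ satisfies
\begin{equation}\label{kernel}
|\Gamma_a(z)|\le c\,\log\Big(1+\frac1{a|z|}\Big).
\end{equation}

For $a\ge1$ and bounded continuous $m$, put $T_am=\Gamma_a*(mV)$. By
\eqref{kato} and \eqref{kernel}, the part of the kernel in
$\{|z|<\delta\}$ contributes $o(1)\norm m_\infty$ as $\delta\to0$,
uniformly in the point and in $a$. On the rest of the plane the kernel is
continuous and bounded by $c/(a|z|)$. Consequently $T_am$ is continuous
and tends to zero at infinity, and $\norm{T_a}\to0$ as $a\to+\infty$.

For large $a$, let $m=(I-T_a)^{-1}1$ and $\sigma=e^{az}m$. Then $m\to1$
at infinity, $\norm{m-1}_\infty\to0$ as $a\to+\infty$, and
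\[
\sigma(z)=e^{az}+\int G\big(a(z-w)\big)\,\sigma(w)\,dV(w).
\]
Thus $\Delta\sigma=\sigma V$. The gradient of $\sigma$ is square
integrable on each disc $B$, because
\[
\int_B\Big(\int\frac{d|V|(w)}{|z-w|}\Big)^2dz
\le c_B\iint\Big(1+\log^+\frac1{|w-w'|}\Big)\,d|V|(w)\,d|V|(w'),
\]
which is finite by \eqref{kato}.

If $e^{az}m'$ is another solution, set $r=m'-1-T_am'$. This function is
continuous, tends to zero at infinity, and satisfies
$\db(\partial+a)r=0$. The symbol of that operator has just two real
zeros, so $r$ is a sum of two polynomials multiplied by distinct
unimodular exponentials. Convolution with a suitable Schwartz function
isolates either summand and preserves decay at infinity. Both polynomials
therefore vanish. Hence $r=0$ and $m'=m$.
\end{proof}

\section{Proof of Theorem \ref{cgo}}
\label{sectionCGO}

As in \cite{BrownUhlmann}, we work with the system
\begin{equation}\label{dirac}
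\db\phi=-(\partial\ell)\,\psi,\qquad
\partial\psi=-(\db\ell)\,\phi .
\end{equation}

\begin{lemma}\label{primitive}
If $\phi,\psi\in L^4_\loc(\C)$ satisfy \eqref{dirac}, then there is a
solution $v\in W^{1,3}_\loc(\C)$ of $\nabla\cdot e^{2\ell}\nabla v=0$
with $e^\ell\partial v=\phi$ and $e^\ell\,\db v=\psi$.
\end{lemma}
\begin{proof}
The functions $e^{\pm\ell}$ are in $L^4_\loc$, and their gradients
$\pm e^{\pm\ell}\nabla\ell$ are in $L^{4/3}_\loc$. By \eqref{dirac},
$\db\phi$ and $\partial\psi$ are also in $L^{4/3}_\loc$. Mollifying
$\phi$ and $\psi$ therefore justifies the product rule, which gives
\[
\db(e^{\pm\ell}\phi)=e^{\pm\ell}\big(-\psi\,\partial\ell\pm\phi\,\db\ell\big),
\qquad
\partial(e^{\pm\ell}\psi)=e^{\pm\ell}\big(-\phi\,\db\ell\pm\psi\,\partial\ell\big).
\]
With the lower signs the two expressions are equal. The form
$e^{-\ell}(\phi\,dz+\psi\,d\bar z)$ is thus closed. Its coefficients are
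in $L^3_\loc$, so it equals $dv$ for some $v\in W^{1,3}_\loc$. With the
upper signs the two expressions add up to zero, and so
\[
\nabla\cdot e^{2\ell}\nabla v
=2\db(e^\ell\phi)+2\partial(e^\ell\psi)=0 .\qedhere
\]
\end{proof}

We look for $\phi=e^{az}(1+h)$ and $\psi=e^{\bar a\bar z}n$. The system
\eqref{dirac} becomes
\begin{equation}\label{amplitudes}
\db h=-e_{-a}(\partial\ell)\,n,\qquad
\partial n=-e_a(\db\ell)(1+h).
\end{equation}
Define operators on $L^4(\C)$ by
\[
Pu=\CTb\big((\db\ell)u\big),\qquad Qu=\CT\big((\partial\ell)u\big).
\]
Their norms are at most $c\norm{\nabla\ell}_2$, because the product of an
$L^2$ function and an $L^4$ function lies in $L^{4/3}$.

\begin{lemma}\label{small}
$\norm{Pe_aQ}_{L^4\to L^4}\to0$ as $|a|\to\infty$.
\end{lemma}
\begin{proof}
If $q\in C_c^\infty(\C)$, the functions $\CT(qu)$ with $\norm u_4\le1$
are bounded in $W^{1,4}$ on each disc, by the Calder\'on--Zygmund
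inequality. They are also uniformly $O(1/|z|)$ at infinity. Hence
$u\mapsto\CT(qu)$ is compact on $L^4(\C)$. Approximating $\partial\ell$
in $L^2$ shows that $Q$ is compact, and the same argument applies to $P$.

For each $u\in L^4$, the Riemann--Lebesgue lemma shows that $e_au\to0$
weakly, and so $Pe_au\to0$ in norm. The operators $Pe_a$ are uniformly
bounded, so this convergence is uniform on compact sets of $u$. In
particular it is uniform on the image of the unit ball under $Q$.
\end{proof}

Choose $R_0$ so that $\norm{Pe_aQ}\le\frac12$ for $|a|>R_0$. For such $a$
we set
\[
n=-\big(I-Pe_aQe_{-a}\big)^{-1}\CTb\big(e_a\db\ell\big),\qquad
\rho=-e_{-a}(\partial\ell)\,n,\qquad h=\CT\rho .
\]
Here $\CTb(e_a\db\ell)\in L^4$, since $\db\ell$ has compact support and
so lies in $L^{4/3}$. The first equation in \eqref{amplitudes} holds by
the definition of $h$. The second holds because $h=-Qe_{-a}n$, which
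gives
\[
n=-\CTb\big(e_a\db\ell\big)-Pe_ah=-\CTb\big(e_a(\db\ell)(1+h)\big).
\]
Lemma \ref{primitive} now provides a solution $v$ of the form
\eqref{cgoform}. Finally,
\[
\norm n_4\le2\norm{\CTb(e_a\db\ell)}_4,\qquad
\norm\rho_{4/3}\le\norm{\partial\ell}_2\norm n_4,\qquad
\norm h_4\le c\norm\rho_{4/3}.
\]
So \eqref{cgoest} holds with $\omega(a)$ a constant multiple of
$\norm{\CTb(e_a\db\ell)}_4$. This function belongs to $L^4(\C)$ by
Proposition \ref{L4}, and Theorem \ref{cgo} is proved.

\section{Proof of Theorem \ref{main}}
\label{sectionMain}

We extend $A_j$ by the identity matrix outside $\Omega$. In this section,
a solution in an open set $U$ is a distributional solution in
$H^1_\loc(U)\cap C(U)$. Mollification shows that the weak form of the
equation may be tested with any compactly supported function in
$H^1(U)\cap C(U)$. The boundary data enter only through the next lemma.

\begin{lemma}\label{glue}
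Let $U\supset\overline\Omega$ be open. Every solution in $U$ for
$(A_1,V_1)$ agrees on $U\setminus\Omega$ with a solution in $U$ for
$(A_2,V_2)$.
\end{lemma}
\begin{proof}
Inside $\Omega$, replace the given solution by a solution for $(A_2,V_2)$
with the same Cauchy data. The boundary values agree, so the new function
$u$ is continuous and belongs to $H^1_\loc(U)$. The weak conormal
derivatives agree, so it solves the equation across $\partial\Omega$.

If $V_j\in L^p$ and all $H^1$ solutions are admitted in the Cauchy data,
continuity needs a separate argument. In that case $V_2u\in L^s_\loc$ for
some $s>1$. The real and imaginary parts of $u$ are then continuous by the
De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}.
\end{proof}

We use the following facts about isothermal coordinates; see
\cite{AIM} and \cite{ALP}. For a conformal structure $A$ which is the
identity outside a compact set, there is a unique quasiconformal map
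$\Phi$ of the plane with
\[
\Phi_*A=I,\qquad \Phi(z)=z+O(1/|z|)\quad\text{as }|z|\to\infty .
\]
Both $\Phi$ and $\Phi^{-1}$ are locally H\"older continuous. Composition
with either preserves $H^1_\loc\cap C$, and
\[
\int A\nabla(u\circ\Phi)\cdot\nabla(\eta\circ\Phi)
=\int\nabla u\cdot\nabla\eta
\]
for $u,\eta$ in that class with $\eta$ compactly supported.

Let $\Phi_j$ correspond to $A_j$, and let $\nu_j=(\Phi_j)_*V_j$. Then
$u\circ\Phi_j$ is a solution for $(A_j,V_j)$ exactly when
$\Delta u=u\nu_j$. On bounded sets we have
$|z-w|\le c\,|\Phi_j(z)-\Phi_j(w)|^\theta$ for some $\theta>0$. This shows
that $\nu_j$ satisfies \eqref{kato}. For large $a$, let
$\sigma_j=e^{az}m_j$ be the solution given by Proposition \ref{faddeev}
for $\nu_j$.

\begin{lemma}\label{outside}
The maps $\Phi_1$ and $\Phi_2$ agree outside $\Omega$. For all large $a$,
the functions $\sigma_1$ and $\sigma_2$ agree outside
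$\Omega'=\Phi_1(\Omega)=\Phi_2(\Omega)$.
\end{lemma}
\begin{proof}
By Lemma \ref{glue}, $\sigma_1\circ\Phi_1$ agrees outside $\Omega$ with a
solution $u$ for $(A_2,V_2)$ in the whole plane. As $|z|\to\infty$,
\[
e^{-a\Phi_2}u=e^{a(\Phi_1-\Phi_2)}\,(m_1\circ\Phi_1)\longrightarrow1 .
\]
The uniqueness in Proposition \ref{faddeev} gives
$u=\sigma_2\circ\Phi_2$. Therefore
\begin{equation}\label{ratio}
e^{a(\Phi_1(z)-\Phi_2(z))}=\frac{m_2(\Phi_2(z))}{m_1(\Phi_1(z))},
\qquad z\notin\Omega .
\end{equation}
The right hand side tends to $1$ as $a\to+\infty$ through all real
values. This is possible only if $\Phi_1(z)=\Phi_2(z)$. The two maps are
bijections of the plane, so they send $\Omega$ to the same set, and
\eqref{ratio} says that $m_1=m_2$ outside that set.
\end{proof}

We now fix $a$ so large that Lemma \ref{outside} applies and
$\norm{m_j-1}_\infty\le\frac12$. We also fix a disc
$D\supset\overline{\Omega'}$. Multiplying $az+\log m_j$ by a smooth cutoff
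equal to one on $D$ gives a compactly supported $\ell_j\in H^1(\C)$ with
$e^{\ell_j}=\sigma_j$ in $D$.

Let $v,\eta\in H^1_\loc(D)\cap C(D)$, with $\eta$ compactly supported.
Testing the equation for $\sigma_j$ with $v\eta$, we find that
\begin{align*}
\int\nabla(\sigma_jv)\cdot\nabla\eta+\int\sigma_jv\eta\,d\nu_j
&=\int\nabla(\sigma_jv)\cdot\nabla\eta-\int\nabla\sigma_j\cdot\nabla(v\eta)\\
&=\int\sigma_j^2\,\nabla v\cdot\nabla(\eta/\sigma_j).
\end{align*}
Multiplication by $\sigma_j$ is a bijection of $H^1_\loc(D)\cap C(D)$.
Hence, in $D$,
\begin{equation}\label{liouville}
\nabla\cdot\sigma_j^2\nabla v=0
\quad\Longleftrightarrow\quad
\Delta(\sigma_jv)=\sigma_jv\,\nu_j .
\end{equation}

Suppose that $v_j\in W^{1,3}(D)$ satisfy
$\nabla\cdot\sigma_j^2\nabla v_j=0$ for $j=1,2$. They are continuous by
the Sobolev embedding theorem. We apply Lemma \ref{glue} to
$(\sigma_1v_1)\circ\Phi_1$ in $U=\Phi_1^{-1}(D)=\Phi_2^{-1}(D)$, compose
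the result with $\Phi_2^{-1}$, and divide by $\sigma_2$. By Lemma
\ref{outside} and \eqref{liouville}, this produces a function
$\tilde v\in H^1(D)$ with
\[
\nabla\cdot\sigma_2^2\nabla\tilde v=0\quad\text{in }D,\qquad
\tilde v=v_1\quad\text{in }D\setminus\Omega' .
\]
The field $\sigma_1^2\nabla v_1-\sigma_2^2\nabla\tilde v$ is square
integrable, divergence free and compactly supported in $D$. The function
$\tilde v-v_1$ is compactly supported in $D$ as well. Consequently
\[
\int_D\big(\sigma_1^2\nabla v_1-\sigma_2^2\nabla\tilde v\big)\cdot\nabla v_2=0,
\qquad
\int_D\sigma_2^2\,\nabla(\tilde v-v_1)\cdot\nabla v_2=0 .
\]
The sum of these identities is \eqref{ortho} with
$W=\sigma_1^2-\sigma_2^2$. Theorem \ref{density} gives
$\sigma_1^2=\sigma_2^2$ in $D$.

The quotient $\sigma_1/\sigma_2$ is continuous, takes only the values
$\pm1$, and equals $1$ outside $\Omega'$. So $\sigma_1=\sigma_2$
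everywhere. Since $\Delta\sigma_j=\sigma_j\nu_j$ and $\sigma_j$ has no
zeros, it follows that $\nu_1=\nu_2$.

The map $\Psi=\Phi_2^{-1}\circ\Phi_1$ is quasiconformal, is the identity
outside $\Omega$, and satisfies $\Psi_*A_1=A_2$ and $\Psi_*V_1=V_2$. If
$A_1=A_2$, then $\Phi_1=\Phi_2$, so $\Psi$ is the identity and $V_1=V_2$.
This completes the proof of Theorem \ref{main}.

\end{document}
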